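\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\GG}{\mathcal G}
\newcommand{\Sf}{\mathcal S}

\begin{document}
\title{Global well-posedness of the binormal flow for rectifiable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the binormal flow of infinite curves, parametrized by arclength, whose second derivative lies in $H^{-1}(\R)$. Locally this only requires the curve to be rectifiable. We prove that the flow of smooth curves extends continuously to such a curve if and only if it contains no tree-like arc, that is, it never retraces its own path. The extension is global in time, and every weak solution with curvature uniformly locally in $L^p$, $p>1$, coincides with it. If the initial curve has finite total curvature and no cusp, the curvature at time $t$ is $O(|t|^{-1/2})$ as $t\to0$. No smallness is assumed, and the number and positions of the corners are arbitrary.
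\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The binormal flow moves a curve in $\R^3$, parametrized by arclength $x$, according to
\begin{equation}\label{bf}
\chi_t=\chi_x\wedge\chi_{xx}.
\end{equation}
It goes back to Da Rios \cite{DR} as a model for thin vortex filaments. The tangent vector $T=\chi_x$ solves the Schr\"odinger map equation $T_t=T\wedge T_{xx}$, whose scale-invariant Sobolev space is $\dot H^{1/2}$. Hasimoto \cite{Ha} reduced \eqref{bf} to the focusing cubic Schr\"odinger equation (NLS) for a filament function whose modulus is the curvature $c=|T_x|$.

Call a curve \emph{regular} if it is smooth, and straight outside a bounded interval. It is classical that regular data give global smooth solutions with $c\in L^\infty_tL^2_x$; see \cite{Ha,SSB,CSU}. Corners are much harder, since they correspond to Dirac masses for NLS. These lie outside the range $H^s$, $s>-1/2$, in which NLS is well-posed \cite{HKV}.

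Guti\'errez, Rivas and Vega \cite{GRV} described the self-similar solutions, which start from two half-lines meeting at a corner. Banica and Vega \cite[Theorem 1.2]{BV} solved \eqref{bf} on $[-1,1]$ for curves that are $\mathcal C^4$ except for one corner at $x=0$. They assume that
\begin{equation}\label{BVhyp}
\|(1+x^4)c\|_{L^2}+\||x|^{2\gamma}c\|_{L^\infty(-1,1)}
\end{equation}
is small in terms of the angle, for some $0<\gamma<1/4$, and they obtain uniqueness among small perturbations of the self-similar solution. See also \cite{Gu}. Polygonal lines with corners at the integers and decaying angles were treated in \cite{BV2,BLTV1}, and rougher solutions of the same form in \cite{BLTV2}. In these works uniqueness refers to a prescribed form of the filament function. For closed rectifiable curves, Jerrard and Smets \cite{JS} constructed generalized solutions and proved weak-strong uniqueness.

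Two questions remain. One is whether the smallness and the special structure of the data can be removed. The other is whether the solutions are unique in a natural class and stable under all approximations of the data. We answer both.

From now on a \emph{curve} is a Lipschitz map $\chi:\R\to\R^3$ with $|T|=1$ almost everywhere. We set
\[
\X=\{\chi:\ T_x\in H^{-1}(\R)\},\qquad
\operatorname{dist}(\chi^1,\chi^2)=\sup_{[0,1]}|\chi^1-\chi^2|+\|T^1_x-T^2_x\|_{H^{-1}}.
\]
Membership in $\X$ restricts only the behaviour at infinity. It holds if $T$ has bounded variation, and also if $T-A^\pm\in L^2(\R_\pm)$ for two unit vectors $A^\pm$.

Following \cite{HL,BGLY}, an arc $\chi|_{[x,y]}$, $x<y$, is \emph{tree-like} if it factors through a continuous map $p$ from $[x,y]$ to a real tree with $p(x)=p(y)$. The simplest example is a path followed by its reverse. A curve is \emph{reduced} if it has no tree-like arc, and $\X_r$ is the set of reduced curves in $\X$. Locally injective curves are reduced, because a locally injective path in a real tree is injective.

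An \emph{admissible solution} on a time interval $I$ of positive length is a continuous map $\chi:I\times\R\to\R^3$ with the following properties. Each $\chi(t)$ is a curve. The derivative $T_x$ is a function, and for every compact interval $J\subset I$ there is $p>1$ with
\begin{equation}\label{adm}
\sup_{y\in\R}\int_J\int_y^{y+1}|T_x|^p\,dx\,dt<\infty.
\end{equation}
Finally, \eqref{bf} holds in the sense of distributions. No decay in $x$ is required. Our results are the following.

\begin{theorem}[The initial value problem for rectifiable curves]\label{main}
The solution map $(t,\chi_0)\mapsto\chi(t)$ for regular data has a unique continuous extension
\[
\R\times\X_r\ni(t,\chi_0)\longmapsto\Sf_t\chi_0\in\X_r.
\]
It has the following properties.

i) $\Sf_0$ is the identity and $\Sf_{t+s}=\Sf_t\Sf_s$.

ii) If $\chi$ is an admissible solution with $\chi(0)\in\X$, then $\chi(0)$ is reduced and $\chi(t)=\Sf_t\chi(0)$.

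iii) If $\chi_0\in\X\setminus\X_r$ and $t\ne0$, there are regular curves $\chi_0^j\to\chi_0$ in $\X$ such that $\Sf_t\chi_0^j$ has no convergent subsequence in $\X$.

iv) For unit vectors $A^\pm$, the set of reduced curves with $T-A^\pm\in L^2(\R_\pm)$ is invariant. On this set the flow is jointly continuous for the distance $|\chi^1(0)-\chi^2(0)|+\|T^1-T^2\|_{L^2(\R)}$, and it satisfies the weak formulation of \cite{JS}: for $X\in\mathcal C_c^\infty(\R^3,\R^3)$,
\begin{equation}\label{JSid}
\frac d{dt}\int X(\chi)\cdot T\,dx=-\int D(\operatorname{curl}X)(\chi):(T\otimes T)\,dx.
\end{equation}
\end{theorem}

If $T_0$ has bounded variation, its \emph{curvature measure} $\mu$ is $|\partial_xT_0|$ with each atom replaced by the angle between $T_0(x^-)$ and $T_0(x^+)$. A \emph{cusp} is a point where this angle is $\pi$.

\begin{theorem}[Curves of finite total curvature]\label{ftc}
Suppose that $T_0$ has bounded variation and that $\chi_0$ has no cusp. Then $\chi_0\in\X_r$, and $\chi(t)=\Sf_t\chi_0$ is the unique admissible solution on $\R$ with datum $\chi_0$. For every $R>0$ there is $C=C(\chi_0,R)$ such that, for $0<|t|\le R$:

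i) $\|\chi_{xx}(t)\|_{L^\infty}\le C|t|^{-1/2}$ and $\sup_x|\chi(t,x)-\chi_0(x)|\le C|t|^{1/2}$;

ii) for almost every $x$,
\[
|T(t,x)-T_0(x)|\le C\int\log\Big(1+\frac{|t|^{1/2}}{|x-y|}\Big)\,d\mu(y).
\]
Moreover:

iii) if $\int|y|^k\,d\mu<\infty$ for an integer $k\ge0$, then
\[
\chi\in L^\infty_{loc}(\R\setminus\{0\},W^{k+2,\infty}_{loc})\cap\mathcal C(\R\setminus\{0\},\mathcal C^{k+1}_{loc}).
\]
\end{theorem}

For the data of \cite{BV}, Theorem \ref{ftc} applies with $k=3$ as soon as the first norm in \eqref{BVhyp} is finite. It gives a global solution, of class $\mathcal C^4$ for $t\neq0$. By Cauchy--Schwarz, ii) improves the rate of convergence of the tangent away from the corner from $|t|^{1/6^-}$ to $|t|^{1/4}$. The self-similar solutions show that the exponents in i) are optimal. The solutions of \cite{GRV,BV,BV2} have curvature $O(|t|^{-1/2})$, so they are admissible and coincide with ours.

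Theorem \ref{main} works half a derivative below scaling. It allows spirals, cusps without retracing, and nowhere continuous tangents. At this level the product in \eqref{bf} need not be defined. The solution is then understood as the unique limit of smooth solutions, and in case iv) also through \eqref{JSid}. Closed curves are not covered. We note that the non-uniqueness for polygonal lines announced in \cite{BW} is incompatible with ii). The frames there are defined by an overdetermined system, (2.2) in \cite{BW}, whose compatibility conditions are not met by the chosen coefficients.

Here is the idea of the proofs. We do not use NLS for rough data. We use instead the Lax pair of the Schr\"odinger map \cite{Ta} and Sym's formula for the curve \cite{Sy}. To a curve in $\X$ we attach a bounded holomorphic matrix $M(\lambda)$ on the upper half-plane. The flow acts by $M\mapsto\Psi Me^{-2i\lambda^2t\sigma_3}$, where $\Psi$ is entire and unitary on $\R$. This relation determines $\Psi$, and is stable under limits, provided that $\det M$ has no exponential factor at infinity. We show that this condition holds exactly for reduced curves. For Theorem \ref{ftc} we compare the solution at $(t,x)$ with the datum at $x+4t\operatorname{Re}\lambda$. This leads to a $\bar\partial$-equation whose source is controlled by $\mu$.

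Several ingredients have antecedents. Factorization in loop groups is a classical way to construct integrable flows \cite{SW,TU}. Kotani \cite{Ko} combined it with Weyl functions; see also \cite{KWXZ} for NLS. Lemma \ref{weyl} is an $SU(2)$ counterpart of the Szeg\H o theorem of Bessonov and Denisov \cite{BD}; for discrete $SU(2)$ factorization under a Szeg\H o condition see \cite{ALMTW}. For imaginary $\lambda$ our transfer matrix is the hyperbolic development of Hambly and Lyons \cite{HL}. Thus Proposition \ref{red} is related to the length conjecture for signatures, studied in \cite{BG} and proved by other means in \cite{Me}. The passage from a valuation to a tree is as in \cite{MS}. The scalar correction in \S\ref{dbar} and the use of a $\bar\partial$-equation are inspired by nonlinear steepest descent \cite{DZ,DM}.

Section \ref{s2} treats a single curve. Theorem \ref{main} is proved in Section \ref{s3} and Theorem \ref{ftc} in Section \ref{s4}. The Appendix justifies the Lax pair for admissible solutions.

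\section{Weyl solutions of a rectifiable curve}\label{s2}

\subsection{The space $\X$}\label{space}
For an interval $I$ let
\[
E(I)=\|T_x\|_{H^{-1}(I)}^2=\min_N\int_I\big(|T-N|^2+|N_x|^2\big)\,dx.
\]
If curves converge locally uniformly to a curve, their tangents converge weakly in $L^2_{loc}$. They then converge strongly, since all have modulus one. A partition of unity now shows that $\chi^j\to\chi$ in $\X$ if and only if the convergence is locally uniform and
\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{j\to\infty}\big(E_j(-\infty,-R)+E_j(R,\infty)\big)=0.
\end{equation}

Suppose that $I$ is a half-line and that $E(I)$ is small. For the minimizer $N$, the function $|N|-1$ is small in $H^1(I)$, hence uniformly. Dividing by $|N|$, we obtain a field $N$ with
\begin{equation}\label{unitN}
|N|=1,\qquad\int_I\big(|T-N|^2+|N_x|^2\big)\le4E(I).
\end{equation}
Replacing $T$ on $I=(R,\infty)$ by $N(R)$ changes $T_x$ by $O(E(I)^{1/2})$ in $H^{-1}$. We can do the same on the left, and approximate the remaining part of $T$ in $L^2$ by smooth unit vector fields. Hence regular curves are dense in $\X$.

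\subsection{Transfer matrices and mean type}
We write $\lambda=\xi+i\kappa$ and $\CC_+=\{\kappa>0\}$. For $A\in\R^3$ let $\hat A=\sum A_l\sigma_l$, where the $\sigma_l$ are the Pauli matrices. Thus $\hat A\hat B=A\cdot B+i\widehat{A\wedge B}$. For $u\in\CC^2$ let $u^\perp=(-\bar u_2,\bar u_1)$. For $u\ne0$ define $n(u)\in\mathbb S^2$ by $A\cdot n(u)=\langle\hat Au,u\rangle/|u|^2$.

Let $\GG$ be the group of entire maps $\Psi:\CC\to SL_2(\CC)$ that are unitary on $\R$ and satisfy $\Psi(0)=1$. For $\Psi\in\GG$,
\begin{equation}\label{sym}
\|\Psi(\bar\lambda)\|=\|\Psi(\lambda)\|=\|\Psi(\lambda)^{-1}\|\ge1,\qquad(\Psi(\lambda)u)^\perp=\Psi(\bar\lambda)u^\perp.
\end{equation}
The transfer matrix $P(x,y)\in\GG$ of a $1$-Lipschitz map $\chi$ is defined by $\partial_xP=i\lambda\hat T(x)P$ and $P(y,y)=1$. It satisfies $\partial_\lambda P(x,y)|_{\lambda=0}=i(\hat\chi(x)-\hat\chi(y))$. It is continuous under locally uniform convergence of $\chi$, by Ascoli's theorem and weak convergence in the integral equation. For $x\le y$ and $\lambda\in\CC_+$, Gronwall's lemma gives
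\begin{equation}\label{B}
B(x,y):=e^{i\lambda(y-x)}P(x,y),\qquad\|B(x,y)\|\le\exp\Big(-\kappa\int_x^y(1-|T|)\Big)\le1.
\end{equation}

A scalar, vector or matrix function $F$ on $\CC_+$ is of \emph{bounded type} if its entries are quotients of bounded holomorphic functions. Its \emph{mean type} is $\tau(F)=\limsup_{\kappa\to\infty}\kappa^{-1}\log\|F(i\kappa)\|$. This is the maximum of the mean types of its entries, with $\tau(0)=-\infty$.

\begin{lemma}\label{ca}
Let $f$ (scalar) and $F$ be holomorphic and of bounded type in $\CC_+$.

(a) $\tau(fF)=\tau(f)+\tau(F)$.

(b) If $\limsup\|F\|\le1$ at every real point, then $\|F(\lambda)\|\le e^{\tau(F)\kappa}$.

(c) Let $|f|\le1$, $\Psi\in\GG$, $\xi_0\in\R$, $h>0$ and $A\ge1$. If $|f|\|\Psi\|\le A$ on $\CC_+\cap\{|\lambda-\xi_0|<2h\}$, then, with an absolute constant $C$,
\[
\|\Psi(\lambda)\|\le\big(A/|f(\xi_0+4ih)|\big)^C\qquad\text{for }|\lambda-\xi_0|\le h.
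\]
\end{lemma}
\begin{proof}
Parts (a) and (b) follow from Nevanlinna's factorization, in which the exponential factor of a scalar function is $e^{-i\tau\lambda}$ \cite[Theorems 9 and 10]{dB}. In (b) one applies it to linear functionals of $F$. The boundary hypothesis makes the boundary measure of their log-modulus nonpositive.

For (c), Poisson's inequality above the line of height $\kappa\in(0,2h)$ gives
\[
\int_{|\xi-\xi_0|<2h}\log\frac1{|f(\xi+i\kappa)|}\,d\xi\le Ch\log\frac1{|f(\xi_0+4ih)|}.
\]
By \eqref{sym}, the subharmonic function $\log\|\Psi\|$ is nonnegative and even in $\kappa$. Its mean on $\{|\lambda-\xi_0|<2h\}$ is therefore at most $C\log(A/|f(\xi_0+4ih)|)$. The submean inequality concludes the proof.
\end{proof}

\subsection{Weyl solutions}
Let $\chi$ be a curve and consider
\begin{equation}\label{ode}
\partial_xm=i\lambda(\hat T\mp1)m.
\end{equation}
A \emph{bounded solution} is a $\CC^2$-valued solution, holomorphic in $\lambda\in\CC_+$, with $|m|\le1$ on $\R\times\CC_+$. It is a \emph{Weyl solution}, written $m_\pm$, if also $|m(x,i)|\to1$ as $x\to\pm\infty$. The two signs are exchanged by $\chi(x)\mapsto\chi(-x)$, so we state results for the upper sign. If $m\neq0$ solves \eqref{ode} and $n=n(m)$, direct differentiation gives
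\begin{equation}\label{ric}
\partial_x\log|m|=\frac\kappa2|T-n|^2,\qquad n_x=-2\xi\,T\wedge n-2\kappa\big(T-(T\cdot n)n\big).
\end{equation}

\begin{lemma}\label{weyl}
(a) Every bounded solution satisfies $E(x,\infty)\le-10\log|m(x,i)|$.

(b) If $E(0,\infty)<\infty$, there is a Weyl solution $m_+$, and $|m_+(x,\lambda)|\to1$ as $x\to\infty$ for every $\lambda\in\CC_+$. Every bounded solution equals $u(\lambda)m_+$ with $u$ holomorphic and $|u|\le1$. In particular $m_+$ is unique up to a constant phase.

(c) There are absolute constants $\epsilon_0,C>0$ such that $-\log|m_+(x,i)|\le CE(x,\infty)$ whenever $E(x,\infty)\le\epsilon_0$.
\end{lemma}
\begin{proof}
At $\lambda=i$ we have $|n_x|\le2|T-n|$. Taking $N=n$ in the definition of $E$ and integrating \eqref{ric} gives (a).

Fix $x$ with $E(x,\infty)\le\epsilon_0$, take $N$ as in \eqref{unitN}, and put $g=2|T-N|+|N_x|$. For $y>x$ choose a unit vector $v_y$ with $n(v_y)=N(y)$, and let $m^y(s)=B(s,y)v_y$ for $s\le y$. Then $|m^y|\le1$. At $\lambda=i$, the function $f=1-n(m^y)\cdot N$ vanishes at $y$. By \eqref{ric}, as long as $f\le1$,
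\[
f'\ge2f(2-f)-g\sqrt{2f}\ge f-\tfrac12g^2.
\]
For small $\epsilon_0$, a continuity argument gives $f(s)+\int_s^yf\le\frac12\int_s^yg^2$ for $s\in[x,y]$. Since $\frac12|T-n|^2\le|T-N|^2+2f$, we get $-\log|m^y(s,i)|\le C\int_s^\infty g^2$. By Montel's theorem, a subsequence of $m^y$ converges as $y\to\infty$. The limit is a Weyl solution that satisfies (c) at $x$.

Any limit of $m_+(s,\cdot)$ as $s\to\infty$ is bounded by one and has modulus one at $i$, so it is constant. Hence $|m_+(s,\lambda)|\to1$ for all $\lambda$, and $m_+$ never vanishes. If $m$ is a bounded solution, $\det(m,m_+)$ is a bounded multiple of $e^{-2i\lambda s}$, hence zero. Thus $m=u(\lambda)m_+$, with $|u|=\lim_{s\to\infty}|m|\le1$. This proves (b). By uniqueness, (c) holds for every $x$ in question.
\end{proof}

For $\chi\in\X$ we call $M=(m_+,m_-)$ a \emph{Weyl matrix} and put $a=\det M$. Then
\begin{equation}\label{Mx}
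M(x)=P(x,y)M(y)e^{-i\lambda(x-y)\sigma_3}.
\end{equation}
So $a$ depends only on $\lambda$, and for $x\le y$,
\begin{equation}\label{aB}
|a|\le|m_+(x)|\le\|B(x,y)\|\le1.
\end{equation}

\subsection{Reduced curves}
\begin{lemma}\label{tree}
If $\chi|_{[x,y]}$ is tree-like, it has inscribed polygons of arbitrarily small mesh that are images of closed edge paths in finite trees, under maps affine on the edges. The transfer matrix along such a polygon is $1$, and $P(x,y)=1$.
\end{lemma}
\begin{proof}
Let $p$ be the loop in the tree and let $(s_l)$ be a partition of $[x,y]$. The points $p(s_l)$ span a finite tree. Take these points and the branch points as its vertices. On $[s_l,s_{l+1}]$ the path $p$ meets every vertex between $p(s_l)$ and $p(s_{l+1})$, and the first visits occur in order. Adding these times to the partition gives the required polygon.

A closed edge path in a tree can be erased by repeatedly cancelling an edge followed by its reverse. The corresponding factors $e^{\pm i\lambda\hat A}$ of the transfer matrix cancel too. Finally, let the mesh tend to zero.
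\end{proof}

\begin{prop}\label{red}
A curve in $\X$ is reduced if and only if $\tau(a)=0$. If it has a tree-like arc of length $\ell$, then $\tau(a)\le-\ell$.
\end{prop}
\begin{proof}
On a tree-like arc $B=e^{i\lambda\ell}$, so the last assertion follows from \eqref{aB}. It remains to show that $\tau(a)=0$ when $\chi$ is reduced.

For a row $\alpha$, a column $\gamma$ and $\Pi\in SL_2$, the product rule for determinants gives
\[
(\alpha\Pi\gamma)(e_k^t\Pi e_l)-(\alpha\Pi e_l)(e_k^t\Pi\gamma)=\det\begin{pmatrix}\alpha\\e_k^t\end{pmatrix}\det(\gamma,e_l).
\]
Let $A,\Pi,D$ be matrices of bounded type, of compatible sizes, with $\Pi$ valued in $SL_2$. Apply the identity to the rows of $A$ and the columns of $D$. Lemma \ref{ca}(a) gives
\begin{equation}\label{four}
\tau(A\Pi)+\tau(\Pi D)\le\max\{\tau(A\Pi D)+\tau(\Pi),\ \tau(A)+\tau(D)\}.
\end{equation}

Put $d(x,y)=\tau(P(x,y))\le|x-y|$. By \eqref{sym} this is a pseudometric. By \eqref{four}, applied to three consecutive transfer matrices, it satisfies the four-point condition. Its metric quotient is connected, hence a real tree \cite[Theorem 3.40]{Ev}. Lemma \ref{ca}(b) gives $\|P(x,y)(i\kappa)\|\le e^{\kappa d(x,y)}$. Expanding at $\kappa=0$ yields
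\begin{equation}\label{chord}
|\chi(x)-\chi(y)|\le d(x,y).
\end{equation}
Thus $\chi$ factors through the tree. As $\chi$ is reduced, the quotient map is injective. It therefore runs along a geodesic, and $d$ is additive along $\R$. Summing \eqref{chord} over partitions gives $d(x,y)=|x-y|$.

Let $\psi_\pm(x)=e^{\pm i\lambda x}m_\pm(x)$, so that $\psi_\pm(x)=P(x,y)\psi_\pm(y)$. Let $g(x)=\tau(m_+(x))$. By Lemma \ref{ca}(b), $\log|m_+(x,i)|\le g(x)\le0$, so $g(+\infty)=0$. For $x<y<z$, use \eqref{four} with $(A,\Pi,D)=(P(x,y),P(y,z),\psi_+(z))$. It gives
\[
g(y)\le\max\{g(x),2(y-z)\}.
\]
Letting $z\to\infty$ and then $y\to\infty$, we find $g=0$. Hence $\tau(\psi_+(x))=-x$, and likewise $\tau(\psi_-(x))=x$. Finally use \eqref{four} with the row $A=\det(\cdot,\psi_-(x))$, with $\Pi=P(x,y)$ and with $D=\psi_+(y)$. We obtain
\[
y-x\le\max\{\tau(a)+y-x,\ x-y\}.
\]
Thus $\tau(a)\ge0$, and equality holds since $|a|\le1$.
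\end{proof}

\section{Proof of Theorem \ref{main}}\label{s3}
Let $\chi_0,\chi_1\in\X$ and $t\in\R$. We say that $\chi_1$ is a \emph{$t$-transform} of $\chi_0$ if there are Weyl matrices $M_l=(m^l_+,m^l_-)$ of $\chi_l$, and $\Psi_{0,0}\in\GG$, such that
\begin{equation}\label{tr}
\begin{gathered}
M_1(x)=\Psi_{x,y}M_0(y)e^{-i\theta\sigma_3},\qquad\theta=\lambda(x-y)+2\lambda^2t,\\
\Psi_{x,y}'(0)=i\big(\hat\chi_1(x)-\hat\chi_0(y)\big)
\end{gathered}
\end{equation}
holds for $x=y=0$. By \eqref{Mx} it then holds for all $x,y$, with $\Psi_{x,y}=P_1(x,0)\Psi_{0,0}P_0(0,y)$. The phases in $M_0$ can be prescribed freely, and an $s$-transform of a $t$-transform is a $(t+s)$-transform. The two curves have the same function $a$, so one is reduced if and only if the other is. Cramer's rule gives
\begin{equation}\label{cramer}
|a|\,\|\Psi_{x,y}\|\le2e^{|\operatorname{Im}\theta|}\qquad\text{on }\CC_+.
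\end{equation}

\subsection{Evolution of the Weyl matrix}
\begin{prop}\label{evol}
If $\chi$ is an admissible solution with $\chi(0)\in\X$, then $\chi(t)$ belongs to $\X$ and is a $t$-transform of $\chi(0)$.
\end{prop}
\begin{proof}
Fix a compact time interval $J\ni0$, and let $\Phi$ be given by Lemma \ref{lax}. Let $m_+^0$ be a Weyl solution of $\chi(0)$. For fixed $\lambda\in\CC_+$ set
\[
m(t,x)=e^{-i(\lambda x+2\lambda^2t)}\Phi(t,x)m_+^0(0),\qquad n=n(m),\qquad\rho=\log|m|.
\]
The function $\rho$ is continuous. Since $\chi_t\cdot T=0$, equations \eqref{laxeq} give
\[
\rho_x=\frac\kappa2|T-n|^2,\qquad\rho_t=2\xi\kappa|T-n|^2+\kappa\,\chi_t\cdot(T-n).
\]
Consequently, for $t\in J$,
\begin{equation}\label{flux}
\Big|\int_y^{y+1}\big(\rho(t,x)-\rho(0,x)\big)dx\Big|\le C_\lambda\int_J\int_y^{y+1}(1+|T_x|)\,|T-n|\,dx\,dt.
\end{equation}
By \eqref{adm} the right side is bounded in $y$. Since $\rho$ increases in $x$ and $\rho(0,\cdot)\le0$, it follows that $\rho$ is bounded above on $J\times\R$. The formula for $\rho_x$ then gives $T-n\in L^2(J\times\R_+)$.

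As $T-n$ is also bounded, H\"older's inequality and \eqref{adm} show that the right side of \eqref{flux} tends to zero when $y\to\infty$. Therefore $\rho(t,+\infty)=\rho(0,+\infty)=0$. Hence $|m|\le1$, and $m(t)$ is a Weyl solution of $\chi(t)$. The same argument applies to $m_-$. Lemma \ref{weyl}(a) gives $\chi(t)\in\X$, and \eqref{tr} holds with $\Psi_{0,0}=\Phi(t,0)$.
\end{proof}

\subsection{Uniqueness and stability of transforms}
\begin{lemma}\label{uniq}
A curve in $\X_r$ has at most one $t$-transform.
\end{lemma}
\begin{proof}
Two such transforms are $0$-transforms of each other, and $\tau(a)=0$. For the corresponding matrices, \eqref{cramer} gives $|a|\|\Psi_{x,x}\|\le2$. By Lemma \ref{ca}(a) and (b), $\|\Psi_{x,x}\|\le1$ on $\CC_+$, hence on $\CC$ by \eqref{sym}. So $\Psi_{x,x}$ is constant, and the second line of \eqref{tr} shows that the curves agree at $x$.
\end{proof}

\begin{prop}\label{stab}
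Let $\chi_0^j\to\chi_0$ in $\X$, with $\chi_0$ reduced, and let $t_j\to t$. If $\chi_1^j$ is a $t_j$-transform of $\chi_0^j$, then $\chi_1^j$ converges in $\X$ to a $t$-transform of $\chi_0$.
\end{prop}
\begin{proof}
By Lemma \ref{uniq} it suffices to argue along subsequences. By Montel's theorem, $M_0^j\to M_0$ locally uniformly. By \eqref{tight} and Lemma \ref{weyl}(c), $M_0$ is a Weyl matrix of $\chi_0$. Thus $a^j\to a$ with $\tau(a)=0$.

There are arbitrarily large $h$ with $a(4ih)\ne0$. Hence \eqref{cramer} and Lemma \ref{ca}(c) show that $\Psi^j_{0,0}$ is bounded on compact subsets of $\CC$. We may assume that $\Psi^j_{0,0}\to\Psi_{0,0}\in\GG$. Then $\chi_1^j(0)$ converges, and we may assume that $\chi_1^j$ converges locally uniformly to a $1$-Lipschitz map $\chi_1$. It follows that $M_1^j\to M_1$, where $M_1$ satisfies \eqref{tr} and \eqref{Mx}, has determinant $a$, and has columns bounded by one. We must show that no length is lost, either locally or at infinity.

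Inequality \eqref{aB} passes to the limit. With \eqref{B} it gives
\[
0=\tau(a)\le-\int_x^y(1-|T_1|).
\]
So $|T_1|=1$ almost everywhere. The columns of $M_1$ never vanish, by \eqref{tr}. Hence $\chi_1\in\X$ by Lemma \ref{weyl}(a).

The first column of $M_1$ is $u\,m_+$, where $m_+$ is a Weyl solution of $\chi_1$, $u$ has no zeros, and $|a|\le|u|\le1$. In particular $\tau(u)=0$. By \eqref{tr},
\[
u^{-1}m_+^0(x)=e^{2i\lambda^2t}\,\Psi_{x,x}^{-1}\,m_+(x).
\]
The left side is of bounded type, with nonpositive mean type. The modulus of the right side has upper limit at most one at every real point. Lemma \ref{ca}(b) gives $|m_+^0(x)|\le|u|$, and letting $x\to\infty$ gives $|u|=1$. The second column is treated in the same way. So $M_1$ is a Weyl matrix, and $\chi_1$ is a $t$-transform of $\chi_0$.

Finally, Lemma \ref{weyl}(a) applied to $\chi_1^j$ gives
\[
\limsup_jE_j(x,\infty)\le-10\log|m_+(x,i)|\longrightarrow0\qquad(x\to\infty),
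\]
and similarly on the left. This is \eqref{tight}.
\end{proof}

\subsection{Construction of the flow}
Solutions with regular data are admissible, so by Proposition \ref{evol} they provide transforms of their data. By density and Proposition \ref{stab}, every $\chi_0\in\X_r$ has a $t$-transform. It is unique and reduced, and we call it $\Sf_t\chi_0$. Joint continuity follows from Proposition \ref{stab}, and i) follows by composing transforms. The extension is unique by density.

Let $\chi$ be as in ii). For almost every $t$ the tangent $T(t)$ is continuous, so $\chi(t)$ is locally injective and hence reduced. By Proposition \ref{evol}, $\chi(0)$ is reduced too, and $\chi(t)=\Sf_t\chi(0)$ for all $t$.

\subsection{Curves with a tree-like arc}
We prove iii). By the symmetry $\chi(t,x)\mapsto\chi(-t,-x)$ we may take $t>0$. Suppose that $\chi_0$ has a tree-like arc of length $\ell$. We claim that for every $x$ there are reduced curves, arbitrarily close to $\chi_0$, whose $t$-transforms satisfy
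\begin{equation}\label{escape}
|m_-^1(x,i)|\le e^{-\ell/20}.
\end{equation}
Grant the claim, and take such a curve within $1/j$ of $\chi_0$, with $x=-j$. By Lemma \ref{weyl}(c), no subsequence of the transforms satisfies \eqref{tight}. By density and the continuity of $\Sf_t$, we can then replace these curves by regular ones. This gives iii).

\emph{Step 1: polygons.} By \S\ref{space} and Lemma \ref{tree}, we can approximate $\chi_0$ by a polygonal line with finitely many vertices and with a tree-like arc of length at least $\ell/2$. Indeed, the lengths of the inscribed polygons converge to $\ell$, so their arclength parametrizations converge to the arc. Elsewhere we approximate $T_0$ by step functions. Giving the edges of the finite tree rational lengths, we can arrange that all vertices have parameters in $\delta\mathbb Z\cap[-L,L]$, for some $\delta>0$ and $L\in\delta\mathbb N$.

For such a polygon, $m_+$ is a constant unit vector $v$ on $[L,\infty)$, with $\hat Tv=v$, and $m_-$ is constant on $(-\infty,-L]$. Since $a=\det(v,m_-(L))$, a small change of the last direction ensures that $a\not\equiv0$. On each lattice interval,
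\[
B=\tfrac12(1+\hat T)+\tfrac z2(1-\hat T),\qquad z=e^{2i\delta\lambda}.
\]
So $a$ is a polynomial in $z$. By Proposition \ref{red} it vanishes at $z=0$ to an order $k$ with $2k\delta=-\tau(a)\ge\ell/2$.

Fix this polygon. Perturb its directions by at most $\epsilon$, so that no two consecutive ones are opposite. The new polygon is reduced, so its polynomial, still denoted $a$, does not vanish at $z=0$. By Hurwitz's theorem, $k$ of its roots, counted with multiplicity, tend to $0$ with $\epsilon$. In the variable $\lambda$ they give $k$ horizontal rows of zeros, with spacing $\pi/\delta$ and heights $N_1,\dots,N_k\to\infty$.

\emph{Step 2: a Blaschke product.} In row $l$ keep the zeros $\zeta$ with $N_l\le\operatorname{Re}\zeta\le2N_l$. Let $\mathcal B=\prod(\lambda-\zeta)/(\lambda-\bar\zeta)$ be the finite product over all the zeros kept. Then
\[
-\log|\mathcal B(\lambda)|=\frac12\sum_\zeta\log\Big(1+\frac{4\kappa\operatorname{Im}\zeta}{|\lambda-\zeta|^2}\Big).
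\]
Put $\xi_1=\frac12\min N_l$. Riemann sums and the inequality $\log(1+s)\le s$ give, respectively,
\begin{equation}\label{blas}
\begin{gathered}
\lim_{\epsilon\to0}\big(-\log|\mathcal B(i)|\big)=\frac{2k\delta}\pi\int_1^2\frac{ds}{1+s^2}>\frac{k\delta}5\ge\frac\ell{20},\\
|\mathcal B(\xi_1+i\kappa)|\ge e^{-Ck\delta\kappa}\quad\text{for small }\epsilon.
\end{gathered}
\end{equation}

\emph{Step 3: Cauchy's formula.} Write $m^0_-(L)=\beta v+av^\perp$, where $|\beta|\le1$ on $\CC_+$. By \eqref{tr} with $y=L$,
\begin{equation}\label{split}
m_-^1(x)=\beta e^{2i\theta}m_+^1(x)+ag,\qquad g=e^{i\theta}\Psi_{x,L}v^\perp.
\end{equation}
All these functions are entire, and $\operatorname{Im}\theta=\kappa(x-L+4t\xi)$. Let $\epsilon$ be small. Then $|ag|\le2$ in the quadrant $\{\xi\ge\xi_1,\ \kappa\ge0\}$, so $ag/\mathcal B$ is holomorphic and bounded there. By \eqref{blas}, $|e^{2i\theta}/\mathcal B|\le1$ on its vertical side.

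Apply the residue theorem to $m_-^1(x)/(\mathcal B(1+\lambda^2))$ in $\{\xi<\xi_1,\ \kappa>0\}$, where $1/\mathcal B$ is bounded. On the vertical side use \eqref{split}, and move the integral containing $ag$ to the real axis. We obtain
\[
\pi\frac{m_-^1(x,i)}{\mathcal B(i)}=\int_{-\infty}^{\xi_1}\frac{m_-^1(x)\,d\lambda}{\mathcal B(1+\lambda^2)}+\int_{\xi_1}^\infty\frac{ag\,d\lambda}{\mathcal B(1+\lambda^2)}+\int_{\xi_1}^{\xi_1+i\infty}\frac{\beta e^{2i\theta}m_+^1(x)\,d\lambda}{\mathcal B(1+\lambda^2)},
\]
where each denominator is the product of $\mathcal B(\lambda)$ and $1+\lambda^2$. On $\R$ we have $|\mathcal B|=1$, $|m_-^1|\le1$ and $|ag|\le1$. The last integral has modulus at most $\pi/\xi_1$. Hence $|m_-^1(x,i)|\le(1+1/\xi_1)|\mathcal B(i)|$, and \eqref{blas} gives \eqref{escape}.

\subsection{Data in $L^2$}
We prove iv). Consider the increasing limits
\[
L_\pm(\chi)=\lim_{y\to\infty}\big(y\mp\chi(\pm y)\cdot A^\pm\big)=\frac12\int_{\R_\pm}|T-A^\pm|^2\,dx\mp\chi(0)\cdot A^\pm.
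\]
For regular data, $\chi(t)-\chi_0$ is Lipschitz and square integrable, so it tends to zero at infinity. Thus $L_\pm$ are conserved. Approximate a general $T_0$ in $L^2(\R)$ by tangents of regular curves. Fatou's lemma gives $L_\pm(\Sf_t\chi_0)\le L_\pm(\chi_0)$, and applying $\Sf_{-t}$ gives equality.

If the data converge in the distance of iv) and the times converge, the evolved curves converge in $\X$. The norms $\|T-A^\pm\|_{L^2(\R_\pm)}$ converge by the conservation of $L_\pm$. So the tangents converge in $L^2(\R)$.

For smooth solutions, \eqref{JSid} follows from $\chi_t\wedge T=T_x$ by integration by parts. Since $|\chi(t,x)|\ge|x|-\max L_\pm$, the integrands are supported in a fixed interval along the approximation. The identity therefore passes to the limit. This completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{ftc}}\label{s4}
\subsection{Reduction to regular data}
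Finite measures belong to $H^{-1}$. Near any $x$, the function $T_0\cdot(T_0(x^-)+T_0(x^+))$ is positive, so $\chi_0$ is locally injective. Hence $\chi_0\in\X_r$. Since $\mu$ is finite and its atoms are smaller than $\pi$, there are $\epsilon,r>0$ such that $\mu(I)\le\pi-3\epsilon$ for all intervals with $|I|\le r$.

Joining the jumps of $T_0$ by great-circle arcs, we can write $T_0(x)=\Gamma(\mu(-\infty,x])$ almost everywhere, with $\Gamma:\R\to\mathbb S^2$ $1$-Lipschitz. Replace $\Gamma$ by a smooth $(1+o(1))$-Lipschitz approximation, and $\mu$ by a mollification $\mu_j$ of $\mathbf 1_{[-j,j]}\mu$. This gives regular curves with curvature at most $(1+o(1))\mu_j$. They converge to $\chi_0$ in $\X$ by \eqref{tight}. For large $j$ their curvatures $c_0$ satisfy, with a fixed $\Lambda$,
\begin{equation}\label{unif}
\int_\R c_0\le\Lambda,\qquad\int_Ic_0\le\pi-2\epsilon\quad\text{if }|I|\le r.
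\end{equation}

It suffices to prove the estimates for regular data and $0<t\le R$, with constants depending only on $\Lambda,\epsilon,r,R$. In iii) they may also depend on $k$, on $\int|y|^kc_0$ and on a compact set of $(t,x)$. Indeed, such estimates pass to the limit. For ii), note that $\log(1+\sqrt t/|\cdot|)\in L^2$, so its convolution with $\mu_j$ converges in $L^2$.

Equation \eqref{bf} also passes to the limit. For each $t\neq0$, $T^j$ converges strongly in $L^2_{loc}$, while $T^j_x$ converges weakly and is bounded by $C|t|^{-1/2}$. The limit satisfies \eqref{adm} for $p<2$, and uniqueness follows from Theorem \ref{main} ii).

\subsection{The Weyl solutions at time zero}
Let $\chi_0$ be regular and satisfy \eqref{unif}. Choose a smooth unit vector $v(y)\in\CC^2$ with $\hat T_0v=v$ and $\langle v',v\rangle=0$. Then $v'=qv^\perp$ and $(v^\perp)'=-\bar qv$, with $|q|=c_0/2$. Write
\[
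m^0_+=\alpha_+v+\beta_+v^\perp,\qquad m^0_-=\beta_-v+\alpha_-v^\perp,\qquad a=\alpha_+\alpha_--\beta_+\beta_-,
\]
where $(\alpha_\pm,\beta_\pm)=(1,0)$ near $\pm\infty$. Equation \eqref{ode} gives
\[
\alpha_+'=\bar q\beta_+,\qquad\beta_+'=-2i\lambda\beta_+-q\alpha_+,\qquad\beta_-'=2i\lambda\beta_-+\bar q\alpha_-.
\]
Since $|\alpha_\pm|\le1$, it follows that
\begin{equation}\label{beta}
|\beta_+(y)|+|\beta_-(y)|\le\int e^{-2\kappa|y-s|}c_0(s)\,ds.
\end{equation}

\begin{lemma}\label{jost}
There are $\kappa_0,C>0$, depending only on $\Lambda,\epsilon,r$, such that for $\kappa\ge\kappa_0$ the function $\alpha_+$ has a logarithm, holomorphic in $\lambda$, and
\[
|\log\alpha_+|\le C,\qquad|\partial_y\log\alpha_+|\le Cc_0,\qquad|a|\ge1/C.
\]
\end{lemma}
\begin{proof}
Let $\gamma(y)$ be the angle between $T_0$ and $n(m_+^0)$. It vanishes near $+\infty$. By \eqref{ric}, $\gamma'\ge2\kappa\sin\gamma-c_0$ wherever $0<\gamma<\pi$. Suppose that $\gamma$ reaches $\pi-\epsilon/2$. Then on some interval $I$ it passes from $\pi-\epsilon/2$ to $\epsilon/2$ while staying between these values, so
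\[
\int_Ic_0\ge\pi-\epsilon+2\kappa|I|\sin(\epsilon/2).
\]
By \eqref{unif} this forces $|I|>r$, which is impossible if $2\kappa r\sin(\epsilon/2)\ge\Lambda$. For such $\kappa$ we therefore have $|\beta_+/\alpha_+|=\tan(\gamma/2)\le C$. Now take $\log\alpha_+=-\int_y^\infty\bar q\beta_+/\alpha_+$, and note that $a=\alpha_+$ near $-\infty$.
\end{proof}

\subsection{A $\bar\partial$-equation}\label{dbar}
Fix $t\in(0,R]$ and $x\in\R$. Let $\chi_1=\chi(t)$ and $h=\kappa_0\sqrt{R/t}$. Thus $h\ge\kappa_0$, and $th^2$ is a constant. In \eqref{tr} we let $y$ depend on $\lambda$:
\[
y=x+4t\xi,\qquad Z(\lambda)=\Psi_{x,y}(\lambda).
\]
From now on $v,q,c_0,\alpha_\pm,\beta_\pm$ are evaluated at this $y$. The point of this choice is that $\theta=-2t|\lambda|^2$ is real. Thus
\begin{equation}\label{mZ}
m^1_\pm(x,\lambda)=e^{\pm2it|\lambda|^2}Z(\lambda)\,m^0_\pm(y,\lambda).
\end{equation}

We have $\|Z\|\le C$ for $|\kappa|\le h$. To see this, freeze $y=x+4t\xi_0$. Then $|\operatorname{Im}\theta|=4t|\kappa(\xi-\xi_0)|\le8th^2$ for $|\lambda-\xi_0|<2h$. So \eqref{cramer}, Lemma \ref{jost} and Lemma \ref{ca}(c) bound $\Psi_{x,y}$ for $|\lambda-\xi_0|\le h$.

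Let $\bar\partial=\frac12(\partial_\xi+i\partial_\kappa)$. Since $\partial_y\Psi_{x,y}=-i\lambda\Psi_{x,y}\hat T_0(y)$, we have $\bar\partial Z=-2it\lambda Z\hat T_0$. Using $\hat T_0v=v$, we find
\begin{equation}\label{w}
w:=e^{2it|\lambda|^2}Zv,\qquad\bar\partial w=2tq\,e^{2it|\lambda|^2}Zv^\perp.
\end{equation}

We glue $w$ to the Weyl solutions by means of a scalar factor. For $\kappa\ge h$ let $f(\lambda)=\log\alpha_+(y,\lambda)$. Then $|f|\le C$ and $|\bar\partial f|\le Ctc_0$. Let $\eta(\kappa)\in[0,1]$ be smooth, equal to $1$ near $(-\infty,h]$ and to $0$ near $[2h,\infty)$, with $|\eta'|\le C/h$. Define
\[
H(\lambda)=\frac1\pi\int(f\bar\partial\eta)(z)\Big(\frac1{\lambda-z}+\frac1z\Big)dA(z),\qquad G(\lambda)=H(\lambda)-\overline{H(\bar\lambda)},
\]
where $dA$ is area measure. Then $G(\bar\lambda)=-\overline{G(\lambda)}$, and $\bar\partial G=f\bar\partial\eta$ for $\kappa>-h$. Moreover
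\[
|\operatorname{Re}G(\lambda)|\le|H(\lambda)-H(\bar\lambda)|\le\frac Ch\int_{h<\operatorname{Im}z<2h}\frac{|\kappa|\,dA(z)}{|\lambda-z||\bar\lambda-z|}\le C.
\]
For the last bound, scale to $h=1$. If $|\kappa|\le4$, the singularity is integrable and the tail is quadratic. If $|\kappa|\ge4$, compare with $\int|\kappa|(s^2+\kappa^2)^{-1}ds$.

Now set $Y=e^Gw$ for $|\kappa|<h$, and for $\kappa>h$ set
\[
Y(\lambda)=e^{G-\eta f}\,m^1_+(x,\lambda),\qquad Y(\bar\lambda)=-\Big(e^{\eta f-G}\,\frac{m^1_-(x,\lambda)}{a}\Big)^\perp,
\]
with the right sides evaluated at $\lambda$. Then $|Y|\le C$ on $\CC$. For $|\kappa|>2h$ the function $Y$ is holomorphic. Elsewhere, off the lines $\kappa=\pm h$, we have $|\bar\partial Y|\le Ctc_0$. This follows from \eqref{w} and from $\bar\partial(G-\eta f)=-\eta\bar\partial f$.

It remains to compute the jumps. Let $\kappa=h$. By \eqref{mZ} and \eqref{sym}, the outer boundary values of $Y$ at $\lambda$ and at $\bar\lambda$ are
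\[
e^{G(\lambda)+2it|\lambda|^2}Z(\lambda)\Big(v+\frac{\beta_+}{\alpha_+}v^\perp\Big),\qquad
e^{G(\bar\lambda)+2it|\lambda|^2}Z(\bar\lambda)\Big(\frac{\bar\alpha_+\bar\alpha_-}{\bar a}\,v-\frac{\bar\alpha_+\bar\beta_-}{\bar a}\,v^\perp\Big).
\]
The inner values are obtained by replacing each parenthesis by $v$. Since $\alpha_+\alpha_-/a=1+\beta_+\beta_-/a$, both jumps are $O(|\beta_+|+|\beta_-|)$. By \eqref{beta}, $\nu=\bar\partial Y$ is a measure with
\begin{equation}\label{nu}
|\nu|\le Ct\,c_0(y)\mathbf 1_{|\kappa|\le2h}\,d\xi\,d\kappa+C\big(e^{-2h|\cdot|}*c_0\big)(y)\,d\xi\,(\delta_h+\delta_{-h})(d\kappa).
\end{equation}
As $dy=4t\,d\xi$, its mass is at most $C(h+1/(th))\le Ch$. The difference between $Y$ and the Cauchy transform of $\nu$ is entire and belongs to $L^1+L^\infty$, so it is constant. Hence
\begin{equation}\label{cauchy}
Y(\lambda)=Y_\infty+\frac1\pi\int\frac{d\nu(z)}{\lambda-z}.
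\end{equation}

\subsection{Estimates for the solution}
For $\kappa\ge4h$ let $n(x,\kappa)=n(m^1_+(x,i\kappa))=n(Y(i\kappa))$. Since $|m_+^1|\ge|a|$, we have $|Y(i\kappa)|\ge1/C$. So \eqref{cauchy} gives $|Y_\infty|\ge1/C$ and
\[
|n(x,\kappa)-n(Y_\infty)|\le Ch/\kappa.
\]
On the other hand, \eqref{ric} and \eqref{aB} give
\[
\frac\kappa2\int|T(t,x)-n(x,\kappa)|^2\,dx\le-\log|a(i\kappa)|\le C.
\]
Therefore $n(Y_\infty)=T(t,x)$ for almost every $x$. By \eqref{ric} again, $|n_x|\le2\kappa|T-n|\le Ch$. Letting $\kappa\to\infty$ yields $\|T_x(t)\|_{L^\infty}\le Ch\le C/\sqrt t$. Integrating \eqref{bf} in time completes the proof of i).

For ii), note that $Y(0)=e^{G(0)}v(x)$ is a unit vector with $n(Y(0))=T_0(x)$. By \eqref{cauchy},
\[
|T(t,x)-T_0(x)|\le C\int\frac{d|\nu|(z)}{|z|}.
\]
Both $th$ and $1/h$ are constant multiples of $\sqrt t$. So the two terms of \eqref{nu} contribute at most
\[
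C\int\log\Big(1+\frac{\sqrt t}{|x-y|}\Big)c_0(y)\,dy\qquad\text{and}\qquad C\int\frac{\sqrt t}{|x-y|+\sqrt t}\,c_0(y)\,dy.
\]
The second is bounded by a multiple of the first, and ii) follows.

For iii), let $(t,x)$ vary in a compact subset of $(0,R]\times\R$. By \eqref{nu}, $\int(1+|z|)^kd|\nu|\le C$. Expanding the kernel in \eqref{cauchy}, and then the smooth map $u\mapsto n(u)$, gives
\[
n(x,\kappa)=\sum_{l=0}^kn_l(x)\kappa^{-l}+O(\kappa^{-k-1}),\qquad n_0=T(t),
\]
with bounded coefficients and a uniform remainder. Insert this in $n_x=-2\kappa(n_0-(n_0\cdot n)n)$. The term of order $\kappa$ vanishes, so
\[
n_x=\sum_{l=0}^{k-1}Q_l(n_0,\dots,n_{l+1})\kappa^{-l}+O(\kappa^{-k})
\]
for some polynomials $Q_l$. Compare the two expansions against test functions. We get $\partial_xn_l=Q_l(n_0,\dots,n_{l+1})$ for $l<k$, and $\partial_xn_k\in L^\infty$. By induction on $s$, $n_l\in W^{s,\infty}$ whenever $s\geq1$ and $l+s\le k+1$. In particular $T(t)$ is bounded in $W^{k+1,\infty}_{loc}$. Continuity in time with values in $\mathcal C^{k+1}_{loc}$ follows by interpolation. This completes the proof of Theorem \ref{ftc}.

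\section{Appendix: The Lax pair for admissible solutions}
\begin{lemma}\label{lax}
Let $\chi$ be an admissible solution on a compact interval $J\ni0$. There is a continuous map $\Phi:J\times\R\to\GG$, of class $W^{1,1}_{loc}$ for each $\lambda$, such that $\Phi(0,0)=1$ and
\begin{equation}\label{laxeq}
\Phi_x=i\lambda\hat T\Phi,\qquad\Phi_t=(2i\lambda^2\hat T+i\lambda\hat\chi_t)\Phi.
\end{equation}
The first equation holds for every $t$, and $\partial_\lambda\Phi(t,x)|_{\lambda=0}=i(\hat\chi(t,x)-\hat\chi(0,0))$.
\end{lemma}
\begin{proof}
Extend $\chi$ continuously to $\R^2$, constant in time on each side of $J$. Put $U=i\lambda\hat T$ and $V=2i\lambda^2\mathbf 1_J(t)\hat T+i\lambda\hat\chi_t$. Since $T\wedge\chi_t=-\mathbf 1_JT_x$, we have $U_t-V_x+[U,V]=0$ in the sense of distributions. Let $U^\epsilon,V^\epsilon$ be mollifications in $(t,x)$. As $U\in L^\infty$ and $V\in L^1_{loc}$,
\[
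F^\epsilon:=U^\epsilon_t-V^\epsilon_x+[U^\epsilon,V^\epsilon]=[U^\epsilon,V^\epsilon]-[U,V]^\epsilon\longrightarrow0\quad\text{in }L^1_{loc}.
\]
By Fubini's theorem, choose $x_0$ and a subsequence along which both coefficients of the polynomial $\lambda\mapsto V^\epsilon(\cdot,x_0)$ converge in $L^1_{loc}(dt)$. Define $\Phi^\epsilon$ by $\Phi^\epsilon(0,x_0)=1$, by $\Phi^\epsilon_t=V^\epsilon\Phi^\epsilon$ on $x=x_0$, and by $\Phi_x^\epsilon=U^\epsilon\Phi^\epsilon$ everywhere.

By the continuity of transfer matrices, $\Phi^\epsilon$ converges locally uniformly to a $\GG$-valued map $\Phi$, which satisfies the first equation for every $t$. Moreover
\[
\partial_x\big((\Phi^\epsilon)^{-1}(\Phi^\epsilon_t-V^\epsilon\Phi^\epsilon)\big)=(\Phi^\epsilon)^{-1}F^\epsilon\Phi^\epsilon.
\]
Integrating from $x_0$ shows that $\Phi_t^\epsilon-V^\epsilon\Phi^\epsilon\to0$ in $L^1_{loc}$, which gives the second equation. Multiply $\Phi$ on the right by $\Phi(0,0)^{-1}$. The last assertion follows by differentiating \eqref{laxeq} at $\lambda=0$.
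\end{proof}

\end{document}
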